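\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\def\k{\Bbbk}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\La{\Lambda}
\def\sd{\mathsf{d}}
\def\End{\operatorname{End}}
\def\ad{\operatorname{ad}}
\def\supp{\operatorname{supp}}
\def\defect{\operatorname{def}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{maintheorem}{MAIN THEOREM}
\newtheorem*{introtheorem}{THEOREM}

\begin{document}

\title[Cyclotomic KLR algebras of bounded defect]
{Cyclotomic quiver Hecke algebras of bounded defect in symmetrizable type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the defect controls cyclotomic quiver Hecke algebras uniformly over all symmetrizable Lie types, ranks and levels. The composition length of an indecomposable projective module is bounded by a function of the defect. For the usual integral parameters, the characters of the simple modules agree with those in characteristic zero once the characteristic exceeds another function of the defect. Both results apply to affine type C.
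\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
A guiding principle of modular representation theory is that a block is only as complicated as its defect allows. Two classical problems make this precise. The first, which goes back to Brauer and Donovan, asks whether the projective modules of a block are bounded in terms of the defect. The second, raised by James \cite{J90}, asks whether the simple modules stop depending on the characteristic when the characteristic is large compared with the defect.

Both problems make sense for the cyclotomic quiver Hecke algebras $R^\La(\beta)$ of Khovanov, Lauda and Rouquier \cite{KL09, KL11, Ro08}, also called cyclotomic KLR algebras. They are attached to a symmetrizable Cartan matrix, a dominant integral weight $\La$ and an element $\beta$ of the positive root cone. The defect is
$$
\defect_\La(\beta)=(\La,\beta)-(\beta,\beta)/2 .
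$$
For Hecke algebras of symmetric groups it is the weight of a block, and it decides the representation type \cite{EN02}. Ariki, Song and Wang \cite{ASW23} determined the representation type in affine type A at all levels, and Ariki, Hudak, Song and Wang \cite{AHSW24} did so in affine type C. The latter paper finds finite and tame algebras of arbitrarily large defect, so the defect no longer decides the representation type. It also names dimensions of simple modules and decomposition numbers as the problems that one hopes to attack in the tame cases. This leaves the question of what the defect does control, particularly for the wild algebras, which form the great majority.

Earlier work on the two problems is concentrated in type A. James's conjecture holds for Hecke algebras of symmetric groups up to weight four (see \cite{Fa07}), and Kleshchev \cite[Conjecture 10.8]{Kl10} proposed a higher level version with the bound $p>\defect_\La(\beta)$. Williamson \cite{Wi17} disproved these bounds; see also \cite{Sp26}. He also showed that every prime is exceptional for some KLR algebra of finite type A \cite{Wi14}. Scopes equivalences \cite{Sc91, We23} give finiteness inside one Weyl group orbit, but they do not compare different ranks. Different ranks in affine type A are compared by runner removal theorems \cite{JM02, DP25, Q26}, which are based on the abacus. Outside type A much less is known about simple modules; see \cite{EM24, BMSS25} for type C.

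In this article we answer both questions for all symmetrizable types at once. The algebra $R^\La(\beta)$ depends on a family of polynomials $Q_{i,j}(u,v)$, its \emph{parameters}. We call the parameters \emph{admissible} if their coefficients are integers of absolute value at most $2^{-a_{ij}-a_{ji}}$ and their leading coefficients are $\pm1$. This includes the parameters of \cite{KL09, KL11}, those attached to quivers in \cite{Ro08}, and those of \cite{AHSW24}.

\begin{maintheorem}
For every $d\ge0$ there are integers $B(d)$ and $N(d)$ with the following properties. Take any symmetrizable Cartan matrix, any dominant integral weight $\La$, and any $\beta\in Q_+$ with $\defect_\La(\beta)\le d$.
\begin{enumerate}
\item Over every field and for all parameters, each indecomposable projective $R^\La(\beta)$-module has composition length at most $B(d)$.
\item If the parameters are admissible and $p>N(d)$ is a prime, then every simple $R^\La(\beta)$-module over $\Q$ remains simple modulo $p$. Hence the simple modules in characteristic $p$ have the same graded characters as those in characteristic zero.
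\end{enumerate}
\end{maintheorem}

The two bounds are independent of the Lie type, the rank, the level and the height of $\beta$. Some condition on the parameters is natural in (2), since the simple characters depend on them \cite{Kas12b}. Any other bound on the coefficients in terms of $a_{ij}$ and $a_{ji}$ would serve equally well. The algebras $\k[x_1,\dots,x_d]/(x_1^2,\dots,x_d^2)$ show that $B(d)\ge 2^d$, and $N(d)$ is unbounded by \cite{Wi14}. We do not try to optimize either function.

Part (1) bounds the Cartan invariants, the Loewy length and the number of arrows at each vertex of the Gabriel quiver. It also gives a finiteness theorem of Donovan type.

\begin{introtheorem}[Morita classes]
Fix a finite field $\k$ and an integer $d$, and consider all cyclotomic KLR algebras over $\k$ of defect at most $d$. The endomorphism algebras of their indecomposable projective modules fall into finitely many isomorphism classes. For each $m$, those algebras with at most $m$ simple modules fall into finitely many Morita equivalence classes.
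\end{introtheorem}

For the algebras of \cite{AHSW24}, which are graded cellular by \cite{EM24}, we obtain the following.

\begin{introtheorem}[affine type C]
Let $R^\La(\beta)$ be of type $C^{(1)}_\ell$ and of defect at most $d$, with $\ell\ge2$ and $\La$ arbitrary. Over every field its decomposition numbers are at most $\sqrt{B(d)}$. In characteristic $p>N(d)$ its graded decomposition numbers are those of characteristic zero.
\end{introtheorem}

The proof uses no Fock space, cellular structure or geometry. First we show that, if $\La-\beta$ is dominant and the defect is bounded, then the support of $\beta$ is a bounded diagram into which boundedly many long chains have been inserted, and $\beta$ is bounded. Next we carry an arbitrary $R^\La(\beta)$-module to such a dominant weight without changing its submodule lattice. The result is a module over a non-cyclotomic KLR algebra. Here we use the extra vertex of Crawley-Boevey \cite{CB01} and the reflections of Lusztig and Saito \cite{Lu96, Sa94}. Their categorical forms are known from work of Kato \cite{Kat14} and Tingley--Webster \cite{TW16}, and we include a short proof of the version that we need.

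The main new step concerns the long chains. Maksimau \cite{Ma18} showed that an edge may be contracted when all strands pass along it in the same direction. In our situation strands pass along a chain in both directions, and contraction is not available. We show instead that each simple module has a word in which every chain is traversed in a bounded number of runs, and that these runs cannot be broken apart. This reduces both parts of the theorem to linear algebra of bounded size. For part (2) we also use the intertwiners of \cite{KKK18}.

\subsection*{Conventions}
The integer $d$ is fixed. A quantity is \emph{bounded} if it is at most a function of $d$ alone. Modules are graded, finite-dimensional left modules, except for the module $Y$ in Section 7. The shift $M\langle m\rangle$ raises degrees by $m$.

\section{Preliminaries}
We fix notation and state the known results on which we rely.

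\subsection{Cartan datum}
Let $(a_{ij})_{i,j\in I}$ be a generalized Cartan matrix, with positive integers $\sd_i$ such that $\sd_ia_{ij}=\sd_ja_{ji}$. We write $\alpha_i$, $\alpha_i^\vee$, $Q_+$ and $W=\langle r_i\rangle$ for the simple roots, the simple coroots, the positive root cone and the Weyl group. The invariant form satisfies $(\alpha_i,\lambda)=\sd_i\langle\alpha_i^\vee,\lambda\rangle$. Distinct vertices $i,j$ are \emph{neighbors} if $a_{ij}\ne0$, and the edge between them is \emph{simple} if $a_{ij}=a_{ji}=-1$.

Let $V(\La)$ be the integrable module of highest weight $\La$. Each of its weights is $W$-conjugate to a dominant one, and $\defect_\La(\beta)$ depends only on the orbit of $\La-\beta$.

Let $U$ be the enveloping algebra of the Lie algebra generated by the Chevalley generators $f_i$. It is graded by $Q_+$, and it is presented by the Serre relations \cite[Theorem 9.11]{Ka90}.

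\subsection{Cyclotomic KLR algebra}
Let $\k$ be a field. The parameters are polynomials with $Q_{i,i}=0$ and $Q_{i,j}(u,v)=Q_{j,i}(v,u)$. For $i\neq j$, $Q_{i,j}$ is homogeneous of degree $-2\sd_ia_{ij}$ when $\deg u=2\sd_i$ and $\deg v=2\sd_j$, and its \emph{leading coefficient}, that of $u^{-a_{ij}}$, is invertible.

For $\gamma\in Q_+$, let $I^\gamma$ be the set of words $\nu=(\nu_1,\dots,\nu_n)$ with $\sum\alpha_{\nu_r}=\gamma$. The KLR algebra $R(\gamma)$ is generated by orthogonal idempotents $e(\nu)$, commuting elements $x_r$, and elements $\psi_r$, subject to the usual relations \cite{KL11, Ro08}. These include
\begin{gather*}
\psi_re(\nu)=e(s_r\nu)\psi_r,\qquad \psi_r^2e(\nu)=Q_{\nu_r,\nu_{r+1}}(x_r,x_{r+1})e(\nu),\\
(\psi_rx_{r+1}-x_r\psi_r)e(\nu)=(x_{r+1}\psi_r-\psi_rx_r)e(\nu)=\delta_{\nu_r,\nu_{r+1}}e(\nu).
\end{gather*}
We have $\deg x_re(\nu)=2\sd_{\nu_r}$ and $\deg\psi_re(\nu)=-(\alpha_{\nu_r},\alpha_{\nu_{r+1}})$. The algebra $R^\La(\gamma)$ is the quotient by the relations $x_1^{\langle\alpha_{\nu_1}^\vee,\La\rangle}e(\nu)=0$. We call $\nu$ a \emph{word of} a module $M$ if $e(\nu)M\ne0$.

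The following facts are in \cite{KL09, KL11, Ro08}.
\begin{itemize}
\item[(K1)] Choose any reduced expression for each permutation $\sigma$, and use it to define $\psi_\sigma$. Then the elements $\psi_\sigma x_1^{m_1}\cdots x_n^{m_n}e(\nu)$ form a basis of $R(\gamma)$. For admissible parameters this holds over $\Z$.
\item[(K2)] Put $f_\nu=f_{\nu_n}\cdots f_{\nu_1}$. There is a linear form $\chi_M$ on $U$, the \emph{character} of $M$, with $\chi_M(f_\nu)=\dim e(\nu)M$. Simple modules are absolutely simple, and their characters are linearly independent.
\item[(K3)] The anti-involution fixing the generators defines a graded dual $M^*$, which has the same words as $M$. There is also an automorphism of $R(\gamma)$ which reverses all words.
\end{itemize}
Reduction modulo $p$ is defined by means of a lattice. By (K2), its composition factors are determined by the character.

\subsection{Categorical action}
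We need three further facts.
\begin{itemize}
\item[(K4)] The algebra $R^\La(\gamma)$ has $\dim V(\La)_{\La-\gamma}$ simple modules, and their characters factor through $U\to V(\La)$, $u\mapsto uv_\La$. There are exact biadjoint restriction and induction functors $E_i$, $F_i$, with $\chi_{E_iM}=\chi_M\circ f_i$ and $\chi_{F_iM}=\chi_M\circ e_i$ on $V(\La)$ \cite{KK12, Kas12a}.
\item[(K5)] Let $n=\langle\alpha_i^\vee,\La-\gamma\rangle\ge0$. The divided power $F_i^{(n)}$ is an equivalence from the $R^\La(\gamma)$-modules killed by $E_i$ to the $R^\La(\gamma+n\alpha_i)$-modules killed by $F_i$ \cite{CR08}.
\item[(K6)] The algebra $R^\La(\beta)$ has a symmetrizing form of degree $-2\defect_\La(\beta)$ \cite{SVV17}. Thus the projective cover of a simple module $L$ has socle $L\langle2\defect_\La(\beta)\rangle$.
\end{itemize}

\section{Dominant weights of bounded defect}
In this section $\mu=\La-\beta$ is a dominant weight of $V(\La)$ with $\defect_\La(\beta)\le d$. Write $\beta=\sum b_i\alpha_i$ and $K=\supp\beta$.

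\begin{definition}
A vertex $i\in K$ is \emph{marked} if $\langle\alpha_i^\vee,\La+\mu\rangle>0$. It is \emph{plain} if it is unmarked and has exactly two neighbors $j$ in $K$, each of which is unmarked, is joined to $i$ by a simple edge, and satisfies $b_j=b_i$.
\end{definition}

\begin{proposition}\label{shape}
The numbers $b_i$, $\sd_i$, $|a_{ij}|$ and $\langle\alpha_i^\vee,\La\rangle$ are bounded for $i,j\in K$. The number of vertices of $K$ that are not plain is bounded. The plain vertices span a disjoint union of boundedly many paths.
\end{proposition}
\begin{proof}
We have
$$
2\defect_\La(\beta)=(\La+\mu,\beta)=\sum_{i\in K}\sd_ib_i\langle\alpha_i^\vee,\La+\mu\rangle ,
$$
and all terms are non-negative. So there are at most $2d$ marked vertices, and $\sum\sd_jb_j\le2d$, where the sum runs over these. At a marked vertex $j$, both $\langle\alpha_j^\vee,\La\rangle$ and $\langle\alpha_j^\vee,\mu\rangle$ are at most $2d$. Hence
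\begin{equation}\label{marked}
\sum_{i\ne j}|a_{ji}|b_i=2b_j-\langle\alpha_j^\vee,\La\rangle+\langle\alpha_j^\vee,\mu\rangle\le 6d .
\end{equation}
Therefore the marked vertices have at most $12d^2$ neighbors in $K$ altogether. For such a neighbor $i$ of $j$, we have $\sd_i|a_{ij}|=\sd_j|a_{ji}|\le12d^2$.

Each connected component of $K$ contains a vertex with $\langle\alpha_i^\vee,\La\rangle>0$, because $\mu$ is a weight of $V(\La)$. Let $J$ be a connected component of the set of unmarked vertices. Then $J$ contains a neighbor of a marked vertex, so there are at most $12d^2$ such components. Put $\beta'=\sum_{i\in J}b_i\alpha_i$. For $i\in J$ we have $\langle\alpha_i^\vee,\beta\rangle=0$. Thus $\langle\alpha_i^\vee,\beta'\rangle\ge0$, with strict inequality for some $i$. By \cite[Theorem 4.3]{Ka90}, $J$ is of finite type. In particular $\sd_i$ and $|a_{ij}|$ are bounded on $J$. Moreover, \eqref{marked} gives
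$$
(\beta',\beta')=-(\beta',\beta-\beta')=\sum_{j\text{ marked}}\sd_jb_j\sum_{i\in J}|a_{ji}|b_i\le12d^2 .
$$
If $J$ is of exceptional type, positive definiteness now bounds the $b_i$. If $J$ is of classical type, the coordinates of $\beta'$ in the standard orthogonal basis are integers whose squares sum to at most $12d^2$. Each $b_i$ is a signed partial sum of these coordinates, or half of one. So $b_i\le12d^2$.

Finally, remove from $J$ the neighbors of marked vertices, the leaves, the branch vertex and the ends of the multiple edge. Boundedly many vertices are removed, and boundedly many paths remain. Along each path the $b_i$ form an arithmetic progression, which extends to the two adjacent vertices. If it is constant, the path consists of plain vertices. Otherwise the path has bounded length, since the $b_i$ are bounded.
\end{proof}

\section{Proof strategy for the main theorem}
The algebras $R^\La(\beta)$ belonging to one Weyl group orbit are derived equivalent, but this does not preserve projective or simple modules. So we cannot assume that $\La-\beta$ is dominant. We shall instead move the modules to the dominant weight by exact functors, and accept that they cease to be cyclotomic.

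\subsection{Reflection}
Let $\theta$ be a linear form on the root lattice. An $R(\gamma)$-module is \emph{$\theta$-semistable} if $\theta(\alpha_{\nu_1}+\dots+\alpha_{\nu_r})\le0$ for each of its words $\nu$ and each $r$. If $\theta(\alpha_i)>0$, then no word of such a module begins with $i$.

\begin{proposition}\label{reflection}
Let $M$ be a $\theta$-semistable $R(\gamma)$-module, and suppose $\theta(\alpha_i)>0$. There is a $(\theta\circ r_i)$-semistable $R(r_i\gamma)$-module $T_iM$ with the following properties.
\begin{enumerate}
\item $T_i$ is an exact graded functor on subquotients of $M$, and it identifies the submodule lattices of $M$ and $T_iM$.
\item The character of $T_iM$ depends only on the character of $M$, and not on the field.
\end{enumerate}
\end{proposition}
\begin{proof}
By (K3), we may prove the statement with all words reversed. Semistability then reads
\begin{equation}\label{ss}
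\chi_M(U_\eta U)=0\quad\text{whenever }\theta(\eta)>0 .
\end{equation}
In particular $\chi_M(f_iU)=0$. We assume $M\neq0$.

Choose a dominant weight $\Xi$ so large that $M$ is an $R^\Xi(\gamma)$-module. Put $N=\langle\alpha_i^\vee,\Xi\rangle$ and $n=\langle\alpha_i^\vee,\Xi-\gamma\rangle$. Since $E_iM=0$, we have $n\ge0$. By (K5), $X=F_i^{(n)}M$ has the same submodule lattice as $M$. Its weight is $\gamma+n\alpha_i=N\alpha_i+r_i\gamma$. Let $\epsilon$ be a primitive homogeneous idempotent of $R(N\alpha_i)$, acting on the first $N$ strands. We define $T_iM=\epsilon X$.

Let $U^i$ be the enveloping algebra of the sum of all negative root spaces other than $\Q f_i$. Then
$$U=U^i\oplus f_iU=U^i\oplus Uf_i .$$
The standard lift $\tilde r_i$ of $r_i$ acts on $V(\Xi)$ and preserves $U^i$. On vectors of $\alpha_i^\vee$-weight $-n$ we have $e_i^{(n)}\equiv\pm\tilde r_i$ modulo $f_iV(\Xi)$. Also $\tilde r_if_i^{(N)}v_\Xi=\pm v_\Xi$ and $f_i^{N+1}v_\Xi=0$. Since
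$$\chi_{T_iM}(u)=\chi_M\bigl(e_i^{(n)}uf_i^{(N)}v_\Xi\bigr)$$
by (K4), we obtain
\begin{equation}\label{char}
\chi_{T_iM}(Uf_i)=0,\qquad \chi_{T_iM}=\pm\chi_M\circ\tilde r_i\ \text{ on }U^i .
\end{equation}
This proves (2), the sign being fixed by positivity.

The form $\chi_M$ is determined by its restriction to $U^i$, and the same is true for each composition factor of $M$. Hence \eqref{char} shows that $\epsilon$ kills no composition factor of $X$. So submodules of $X$ correspond to $\epsilon R^\Xi\epsilon$-submodules of $\epsilon X$, where $R^\Xi=R^\Xi(\gamma+n\alpha_i)$. Decompose $\epsilon R^\Xi\epsilon$ by (K1) along the double cosets of the parabolic subgroup which separates the first $N$ strands from the others. A non-trivial double coset contributes elements passing through a word that begins with $i^{N+1}$, and these vanish in $R^\Xi$. Since $R^\Xi(N\alpha_i)$ is a matrix algebra, $\epsilon R^\Xi\epsilon$ is a quotient of $R(r_i\gamma)$. This proves (1).

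It remains to check \eqref{ss} for $T_iM$ and $\theta'=\theta\circ r_i$. Let $u\in U_\eta$ with $\theta'(\eta)>0$, and let $u'\in U$. Write $u=\sum_ku_kf_i^k$ with $u_k\in U^i_{\eta-k\alpha_i}$. Write $f_i^ku'\in u_k'+Uf_i$ with $u_k'\in U^i$. By \eqref{char},
$$
\chi_{T_iM}(uu')=\pm\sum_k\chi_M\bigl(\tilde r_i(u_k)\,\tilde r_i(u_k')\bigr).
$$
The value of $\theta$ on the weight of $\tilde r_i(u_k)$ is $\theta'(\eta)+k\theta(\alpha_i)>0$. So every term vanishes by \eqref{ss}.
\end{proof}

\subsection{Reduction to a dominant weight}\label{setting}
Let $R^\La(\beta)\ne0$ have defect at most $d$. Write $\La-\beta=w(\La-\beta^+)$, where $\La-\beta^+$ is dominant and $w\in W$ has minimal length. From now on, ``plain'' refers to $\beta^+$.

Put $m_i=\langle\alpha_i^\vee,\La\rangle$. We add a vertex $\infty$ to $I$, with
$$
\sd_\infty=1,\qquad a_{i\infty}=-m_i,\qquad a_{\infty i}=-\sd_im_i .
$$
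Set $Q_{i,\infty}(u,v)=u^{m_i}-v^{\sd_im_i}$ if $m_i>0$, and $Q_{i,\infty}=1$ otherwise. The enlarged matrix is symmetrizable, and admissibility is preserved. We set
$$
\gamma=\alpha_\infty+\beta^+=w^{-1}(\alpha_\infty+\beta).
$$
By Proposition \ref{shape}, the Cartan integers and the $\sd_i$ are bounded on $\supp\gamma$, and the coefficients of $\gamma$ are at most a bounded integer $c\geq1$. No plain vertex is a neighbor of $\infty$.

\begin{theorem}\label{reduction}
For every $R^\La(\beta)$-module $M$ there is an $R(\gamma)$-module $M^\natural$, none of whose words begins with a plain vertex, such that $M\mapsto M^\natural$ has properties \textup{(1)} and \textup{(2)} of Proposition \ref{reflection}.
\end{theorem}
\begin{proof}
Make $M$ into an $R(\alpha_\infty+\beta)$-module by putting the letter $\infty$ in front of each word. The new generators $x_1$ and $\psi_1$ act by zero, as do the idempotents of words not beginning with $\infty$. The only relation that is not immediate is the one for $\psi_1^2$, and this is the cyclotomic relation. The resulting module is $\theta$-semistable for
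$$\theta(\alpha_i)=1\quad(i\in I),\qquad \theta(\alpha_\infty)=-|\beta| .$$

Let $w=r_{i_1}\cdots r_{i_t}$ be reduced. Each $r_{i_1}\cdots r_{i_{k-1}}\alpha_{i_k}$ is a positive root supported on $I$, so $\theta$ is positive on it. Hence $M^\natural=T_{i_t}\cdots T_{i_1}M$ is defined, and it is $(\theta\circ w)$-semistable. If $i$ is plain, then $r_i$ fixes $\La-\beta^+$. The minimality of $w$ gives $w\alpha_i>0$, so that $\theta(w\alpha_i)>0$.
\end{proof}

\section{Words along a long chain}
We keep $\gamma$ and $c$ as in Subsection \ref{setting}. The height of $\gamma$ is not bounded, but only because of the paths of plain vertices. In this section we control the words of a module along these paths.

\subsection{Wirings}
A \emph{chain} is a path $C$ of plain vertices, numbered $1,\dots,n$ with $n\geq 2$, together with two further plain vertices $0$ and $n+1$ that prolong the path. These two are the \emph{ends} of $C$, and they do not belong to $C$. The elements of $C$ have no other neighbors in $\supp\gamma$.

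\begin{definition}
A \emph{$C$-wiring} of a word assigns each of its letters from $C$ to an earlier letter $0$ or $n+1$, subject to the following rule. The letters assigned to a given $0$ read $1,2,\dots,l$ from left to right, and those assigned to a given $n+1$ read $n,n-1,\dots,l$. Either sequence may be empty. An end letter together with the letters assigned to it is a \emph{wire}.
\end{definition}

There are at most $2c$ wires. As a word is read from the left, each wire has a \emph{position}, namely its latest letter. A letter $l$ can only be taken by a wire in position $l-1$ or $l+1$.

\begin{lemma}\label{wiring}
If no word of a module $M$ begins with a letter of $C$, then every word of $M$ has a $C$-wiring. If no word of $M$ ends with a letter of $C$, then the reverse of every word of $M$ has a $C$-wiring.
\end{lemma}
\begin{proof}
By (K3) it suffices to prove the first statement. The form $\chi_M$ vanishes on $\sum_{l\in C}Uf_l$. In $f_\nu$, move each $f_l$ with $l\in C$ to the right, using $f_lu=uf_l+[f_l,u]$. Modulo $\sum_{l\in C}Uf_l$, this writes $f_\nu$ as a sum indexed by the ways of assigning each letter from $C$ to an earlier letter $y\notin C$. Each summand is a product of factors
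$$(\ad f_{l_k})\cdots(\ad f_{l_1})f_y ,$$
where $l_1,\dots,l_k$ are the letters assigned to $y$. If $k>0$, such a factor vanishes unless $y$ is an end. For $y=0$ it is computed in type $A_{n+1}$, and it vanishes unless $(l_1,\dots,l_k)=(1,\dots,k)$. The case $y=n+1$ is symmetric. So $\chi_M(f_\nu)=0$ if $\nu$ has no wiring.
\end{proof}

A \emph{system} $\mathcal C$ is a family of chains which, taken together with their ends, are pairwise disjoint. A \emph{letter of} $\mathcal C$ is an element of one of its chains. The \emph{size} of $\mathcal C$ is the number of other vertices in $\supp\gamma$. The number of chains is at most the size.

\begin{lemma}\label{system}
Let $L$ be a simple $R(\gamma)$-module, none of whose words begins with a plain vertex. There is a system $\mathcal C$ of bounded size, whose chains have at least $20c^2$ elements, such that no word of $L$ begins or ends with a letter of $\mathcal C$.
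\end{lemma}
\begin{proof}
Call $i$ \emph{terminal} for a module if one of its words ends with $i$. We first show that, for distinct terminal vertices $i_1,\dots,i_k$ of a simple module $L$, some word of $L$ ends with $(i_k,\dots,i_1)$. The restriction of $L$ has a simple submodule $L'\boxtimes L(i_1)$, where $L(i_1)$ is the one-dimensional $R(\alpha_{i_1})$-module. So $L$ is a quotient of the module induced from it. Each word of $L$ is therefore obtained by inserting $i_1$ in a word of $L'$. Thus $i_2,\dots,i_k$ are terminal for $L'$, and we conclude by induction.

Now suppose that $i_1,\dots,i_k$ lie in a chain $C$ and that no two of them are neighbors. In a wiring of the word just found, these last $k$ letters lie on distinct wires. So $k\le2c$, and $C$ contains at most $4c$ terminal vertices.

Apply this to the interiors of the boundedly many paths of plain vertices. After the terminal vertices are deleted, boundedly many paths remain. From each one with at least $20c^2+2$ vertices we form a chain, using its two extreme vertices as ends.
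\end{proof}

\subsection{Standard words}
Let $\mathcal C$ be a system whose chains have at least $8c$ elements. For a chain $C$, put
$$
h(l)=\min(l,n+1-l),\qquad C[r]=\{l\in C\mid h(l)\ge r\}.
$$
If $D$ is an interval in $C$, a word is \emph{$D$-blocked} if its letters from $D$ occur in contiguous \emph{blocks}, each of which lists $D$ in increasing or in decreasing order.

\begin{definition}
A \emph{piece} is a word of one of the following forms:
\begin{itemize}
\item a single letter that is neither a letter of $\mathcal C$ nor an end;
\item $(j,j-1,\dots,1,0)$ with $0\le j\le n$, for a chain of $\mathcal C$;
\item $(j,j+1,\dots,n,n+1)$ with $1\le j\le n+1$, for a chain of $\mathcal C$.
\end{itemize}
The letters of $\mathcal C$ in a piece form its \emph{run}. A word in $I^\gamma$ is \emph{standard} if it is a concatenation of pieces and has a $C$-wiring for every $C\in\mathcal C$.
\end{definition}

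\begin{lemma}\label{exist}
If no word of a non-zero $R(\gamma)$-module $M$ begins or ends with a letter of $\mathcal C$, then $M$ has a standard word.
\end{lemma}
\begin{proof}
By Lemma \ref{wiring}, it is enough to find a word of $M$ that is a concatenation of pieces. We prove this for modules of any weight $\gamma'\le\gamma$ by induction on the height, assuming only that no word ends with a letter of $\mathcal C$.

Some word of $M$ ends with a piece, since its last letter is one. Choose a longest piece $\pi$ with which a word of $M$ ends. Let $M'\ne0$ be the sum of the spaces $e(\nu,\pi)M$, regarded as a module over the KLR algebra on the remaining strands. Suppose that a word of $M'$ ends with a letter $l$ of $\mathcal C$. By Lemma \ref{wiring}, the reverse of $(l,\pi)$ has a wiring for the chain of $l$. This word has only one wire, so $(l,\pi)$ is a piece, contrary to the choice of $\pi$. Hence the induction hypothesis applies to $M'$.
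\end{proof}

\begin{lemma}\label{rigid}
Let $\nu$ be a standard word and let $C\in\mathcal C$.
\begin{enumerate}
\item The first letter $l$ of each non-empty run in $C$ has $h(l)<4c$. Consequently $\nu$ is $C[4c]$-blocked.
\item If the places $r$ and $r+1$ lie in one $C[4c]$-block of $\nu$, then $s_r\nu$ has no $C$-wiring.
\end{enumerate}
If $\mathcal C$ has bounded size, the number of standard words is bounded.
\end{lemma}
\begin{proof}
Take any $C$-wiring of a concatenation of pieces. We claim that one run increases the maximum of $h$ over the positions of the wires by at most $2$. By symmetry, consider an increasing run $(j,\dots,n)$. Let $l$ be the last letter of this run taken by a given wire. If $l=n$, then $h(l)=1$. If $l<n$, the letter $l+1$ is taken by another wire, which is in position $l$ or $l+2$. That wire has not yet moved during this run, because the run has only reached $l$, and $l$ was taken by the first wire. So $l$ is within distance $2$ of a position occupied before the run. This proves the claim.

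New wires start with $h=0$, and there are at most $2c$ runs in $C$. Hence, before each run, all wires are in positions with
\begin{equation}\label{wait}
h\le4c-2 .
\end{equation}
The first letter of a run is adjacent to such a position, so it has $h<4c$. A run stops at $1$ or at $n$. It therefore contains either all of $C[4c]$ or none of it, which proves (1).

For (2), we may assume that $(\nu_r,\nu_{r+1})=(l,l+1)$. In a wiring of $s_r\nu$, the letter $l+1$ at place $r$ needs a wire in position $l$ or $l+2$. The wires that have moved during the current run are in positions at most $l-1$. The others satisfy \eqref{wait}, because the part of $s_r\nu$ before this run is a concatenation of pieces. But $h(l)\ge4c$ and $h(l+2)\ge4c-1$. So there is no such wire.

Finally, if the size is bounded, then a standard word has boundedly many pieces. By (1), there are boundedly many choices for each of them.
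\end{proof}

\begin{corollary}\label{span}
Suppose that no word of $M$ begins with a letter of $\mathcal C$. Let $\nu$ be standard and $v\in e(\nu)M$. If $r$ and $r+1$ lie in one $C[4c]$-block of $\nu$, then $\psi_rv=0$ and $x_{r+1}v\in\k x_rv$. Moreover, $e(\nu')R(\gamma)v$ is spanned by the vectors
$$\psi_\sigma x_1^{m_1}x_2^{m_2}\cdots v,$$
where $\sigma\nu=\nu'$ and $\sigma$ is increasing on each $C[4c]$-block of $\nu$, for every $C\in\mathcal C$. The reduced expressions of these $\sigma$ may be chosen freely.
\end{corollary}
\begin{proof}
Lemmas \ref{wiring} and \ref{rigid} give $e(s_r\nu)M=0$. So $\psi_r$ kills $e(\nu)M$, and hence so does the linear form $Q_{\nu_r,\nu_{r+1}}(x_r,x_{r+1})$. If $\sigma$ is not increasing on some block, then it has a reduced expression ending in such an $s_r$. Now apply (K1).
\end{proof}

\subsection{Permutations of blocks}
For an interval $D$ with more than $2c^2$ elements, let $D^\circ$ be obtained by removing $c^2$ elements from each end.

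\begin{lemma}\label{blocks}
Let $\nu,\nu'\in I^\gamma$ be $D$-blocked. Suppose that $\sigma\nu=\nu'$ and that $\sigma$ is increasing on each $D$-block of $\nu$. Then $\sigma$ maps each $D^\circ$-block of $\nu$ onto a $D^\circ$-block of $\nu'$, preserving the order.
\end{lemma}
\begin{proof}
Number the $D$-blocks of each word from left to right. For $l\in D$, let $\pi_l(S)$ be the block of $\nu'$ that receives the letter $l$ of the block $S$ of $\nu$. Each $\pi_l$ is a bijection. As a function of $l$, $\pi_l(S)$ is weakly increasing if $S$ is increasing, and weakly decreasing if $S$ is decreasing. There are at most $c$ blocks, so $\pi_l\ne\pi_{l+1}$ for at most $c(c-1)$ values of $l$.

Suppose that $\pi_l=\pi_{l+1}$. Then the letters $l$ and $l+1$ occur in the same order in $S$ and in $\pi_l(S)$, so $\pi_l$ preserves the direction of each block. Let $l<l'$ be two such values. Then $\pi_l$ and $\pi_{l'}$ are bijections between the sets of increasing blocks, and $\pi_l(S)\le\pi_{l'}(S)$ for every increasing $S$. So they agree on these blocks. In the same way they agree on the decreasing blocks. By monotonicity, $\pi$ is constant between $l$ and $l'+1$. We can take $l$ among the first $c^2$ elements of $D$ and $l'+1$ among the last $c^2$. Hence $\pi$ is constant on $D^\circ$ and preserves directions there.
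\end{proof}

Suppose that an interval $D$ has been chosen in each chain of a system of bounded size, with $C\setminus D$ bounded. We call a word \emph{blocked} if it is $D$-blocked for each $D$. Its \emph{units} are its blocks and its remaining single letters. There are boundedly many units, and hence boundedly many blocked words. Lemma \ref{blocks} has the following consequence.

\begin{corollary}\label{few}
Let $\nu$ and $\nu'$ be blocked. There are boundedly many $\sigma$ with $\sigma\nu=\nu'$ that are increasing on the blocks of $\nu$, and the degrees of the elements $\psi_\sigma e(\nu)$ are bounded in absolute value.
\end{corollary}
\begin{proof}
Each such $\sigma$ is a permutation of the boundedly many units defined by the intervals $D^\circ$. Its degree is a sum of terms $-(\eta,\eta')$, one for each pair of units that it exchanges, where $\eta,\eta'$ are the weights of the two units. Every such weight is a simple root or the sum of the simple roots in an interval $D^\circ$. So these terms are bounded.
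\end{proof}

\section{Proof of the first part of the main theorem}
Let $P$ be an indecomposable projective $R^\La(\beta)$-module. Put $M=P^\natural$ and $d_0=\defect_\La(\beta)$. By Theorem \ref{reduction} and (K6), $M$ has the same length as $P$, it has a simple head $L$, and its socle is $L\langle2d_0\rangle$. No word of $M$ begins with a plain vertex.

Choose a system $\mathcal C$ for $L$ by Lemma \ref{system}, and a standard word $\nu$ of $L$ by Lemma \ref{exist}. Let $v\in e(\nu)M$ be a homogeneous vector with non-zero image in $L$, say of degree $m$. It generates $M$, and Corollary \ref{span} applies to it.

We first locate the other composition factors of $M$. A permutation that is increasing on a block can send only the last letter of that block to the last place. So no word of $M$ ends with a letter of $C[4c+1]$, for $C\in\mathcal C$. The intervals $C[4c+1]$ are the chains of a new system $\mathcal C'$ of bounded size, and no word of $M$ begins or ends with a letter of $\mathcal C'$. By Lemma \ref{exist}, every composition factor of $M$ has a word that is standard for $\mathcal C'$. Therefore
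\begin{equation}\label{length}
\operatorname{length}(P)\le\sum_{\nu'}\dim e(\nu')M ,
\end{equation}
where $\nu'$ runs over the boundedly many standard words for $\mathcal C'$.

Fix such a $\nu'$. By Lemma \ref{rigid}, both $\nu$ and $\nu'$ are $C[8c]$-blocked for every $C\in\mathcal C$. Corollaries \ref{span} and \ref{few} show that $e(\nu')M$ is spanned by vectors $\psi_\sigma gv$. Here $\sigma$ runs over a bounded set, $|\deg\psi_\sigma e(\nu)|\le\kappa$ for a bounded $\kappa$, and $g$ is a monomial in a bounded number of the $x_r$. In particular, $e(\nu')M$ lies in degrees at least $m-\kappa$.

The dual $M^*$ has the same words as $M$, and it has the simple head $(L\langle2d_0\rangle)^*$. So it is generated by a vector of $e(\nu)M^*$ of degree $-m-2d_0$. The same argument shows that $e(\nu')M^*$ lies in degrees at least $-m-2d_0-\kappa$. Thus $e(\nu')M$ lies in degrees at most $m+2d_0+\kappa$.

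It follows that $\psi_\sigma gv=0$ whenever $\deg g>2d_0+2\kappa$. Each $x_r$ has positive degree, so only boundedly many monomials remain. Hence $\dim e(\nu')M$ is bounded, and \eqref{length} proves (1) of MAIN THEOREM.

\section{Proof of the second part of the main theorem}
The parameters are now admissible. On $\supp\gamma$ they belong to a finite set of polynomials that depends only on $d$, by Proposition \ref{shape}. We shall prove the following.

\begin{theorem}\label{good}
There is an integer $N(d)$ with the following property. Let $L$ be a simple $R(\gamma)$-module over $\Q$, none of whose words begins with a plain vertex. Then the reduction of $L$ modulo any prime $p>N(d)$ is simple.
\end{theorem}

This implies (2) of MAIN THEOREM. Indeed, let $S$ be a simple $R^\La(\beta)$-module over $\Q$, with reduction $\overline S$. By Theorem \ref{reduction}, $S^\natural$ is simple, and its reduction has the same character as $(\overline S)^\natural$. So $(\overline S)^\natural$ is simple by Theorem \ref{good} and (K2), and therefore $\overline S$ is simple. The reductions of non-isomorphic simple modules are non-isomorphic by (K2). They exhaust the simple modules in characteristic $p$ by (K4).

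\subsection{A subring that detects simplicity}
Choose a system $\mathcal C$ for $L$ by Lemma \ref{system}. Put $e=\sum e(\nu)$, where $\nu$ runs over the standard words. After changing the signs of some generators, we may assume that $Q_{l,l+1}(u,v)=u-v$ for $1\le l<n$ in every chain. This only changes signs in the other parameters.

In each chain take $D=C[4c]^\circ$, and define blocked words and units by means of these intervals. Standard words are blocked. Let $R_\Z$ be the integral form of $R(\gamma)$. Let $A$ be its subring generated by the elements
\begin{equation}\label{gens}
e(\nu'),\qquad x_re(\nu'),\qquad \psi_\tau e(\nu'),
\end{equation}
where $\nu'$ is blocked and $\tau$ exchanges two adjacent units of $\nu'$.

\begin{lemma}\label{detect}
The space $eL$ is an absolutely simple module over $eAe\otimes\Q$.
\end{lemma}
\begin{proof}
By Lemma \ref{exist}, $eL\ne0$. So it is absolutely simple over $eR(\gamma)e$. By Corollary \ref{span}, this algebra acts through the span of elements $\psi_\sigma ge(\nu)$, where $g$ is a monomial, $\nu$ and $\sigma\nu$ are standard, and $\sigma$ is increasing on the $C[4c]$-blocks. By Lemma \ref{blocks}, such a $\sigma$ permutes the units. We may therefore choose its reduced expression as a product of exchanges of adjacent units. Then $\psi_\sigma ge(\nu)\in eAe$.
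\end{proof}

\subsection{A generic module}
Fix a standard word $\nu$ of $L$. Take one indeterminate $t_a$ for each unit $a$ of $\nu$, and write $\Z[t]$ for the resulting polynomial ring. The parabolic subring of $R_\Z$ defined by the units acts on a free $\Z[t]$-module of rank one. The generator $y$ of this module has word $\nu$, the $x_r$ in the unit $a$ act by $t_a$, and the $\psi_r$ inside the blocks act by zero. The relations hold because $Q_{l,l+1}(t_a,t_a)=0$.

Let $Y$ be the induced $R_\Z\otimes\Z[t]$-module. It is free over $\Z[t]$, with basis $\{\psi_\sigma y\}$, where $\sigma$ runs over the permutations that are increasing on the blocks of $\nu$. For such a $\sigma$, the \emph{label} of a place $r$ is the unit containing $\sigma^{-1}(r)$.

The space $e(\nu)L$ contains a non-zero homogeneous vector killed by all $x_r$. By Corollary \ref{span}, this vector is also killed by the $\psi_r$ inside the blocks. So there is a non-zero homomorphism $Y/(t)Y\to L$. Its image $L_\Z$ is a lattice in $L$.

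Order the vertices so that each chain is increasing. Put $P_{i,j}=Q_{i,j}$ if $i<j$, and $P_{i,j}=1$ if $i>j$.

\begin{lemma}\label{seminormal}
The space $Y\otimes\Q(t)$ has a basis $\{y_\sigma\}$, indexed by the same permutations, with the following action. Let $\nu'=\sigma\nu$, and let $a$ and $b$ be the labels of $r$ and $r+1$. Then $y_\sigma$ has word $\nu'$, $x_ry_\sigma=t_ay_\sigma$, and
$$
\psi_ry_\sigma=
\begin{cases}
0&\text{if }a=b,\\
P_{\nu'_r,\nu'_{r+1}}(t_a,t_b)\,y_{s_r\sigma}&\text{if }a\ne b,\ \nu'_r\ne\nu'_{r+1},\\
(y_{s_r\sigma}-y_\sigma)/(t_a-t_b)&\text{if }\nu'_r=\nu'_{r+1}.
\end{cases}
$$
\end{lemma}
\begin{proof}
Put $\varphi_re(\nu')=(\psi_r(x_r-x_{r+1})+1)e(\nu')$ if $\nu'_r=\nu'_{r+1}$, and $\varphi_re(\nu')=\psi_re(\nu')$ otherwise. By \cite[Section 1.3]{KKK18}, these elements satisfy the braid relations and
$$
\varphi_rx_k=x_{s_r(k)}\varphi_r,\qquad
\varphi_r^2e(\nu')=\bigl(Q_{\nu'_r,\nu'_{r+1}}(x_r,x_{r+1})+\delta_{\nu'_r,\nu'_{r+1}}\bigr)e(\nu').
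$$
Equal letters of $\nu$ lie in different units. Hence $\varphi_\sigma y$ is a non-zero multiple of $\psi_\sigma y$ plus shorter terms, and the vectors $\varphi_\sigma y$ form a basis.

Define $y_\sigma$ by dividing $\varphi_\sigma y$ by $\prod P_{\nu_k,\nu_{k'}}(t_{a(k)},t_{a(k')})$. The product is over the inversions $k<k'$ of $\sigma$ with $\nu_k\ne\nu_{k'}$, and $a(k)$ is the unit containing $k$. It is non-zero because $a(k)\ne a(k')$ for an inversion.

If $a=b$, then $s_r\sigma=\sigma s_k$ for some $s_k$ inside a block, and $\varphi_ky=0$. If $a\ne b$, the formulas follow from the relations above and the identity $Q_{i,j}(u,v)=P_{i,j}(u,v)P_{j,i}(v,u)$.
\end{proof}

Let $Y'=\bigoplus e(\nu')Y$, summed over the blocked words. The ring $A$ acts on $Y'$. By Corollary \ref{few}, the rank of $Y'$ is bounded, although the rank of $Y$ is not. The number of variables $t_a$ is also bounded.

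\begin{proposition}\label{finite}
In the basis $\{y_\sigma\}$ of $Y'\otimes\Q(t)$, the matrix entries of the elements \eqref{gens} belong to a finite set of rational functions that depends only on $d$.
\end{proposition}
\begin{proof}
This is clear for $e(\nu')$ and $x_re(\nu')$. We compute $\psi_\tau y_\sigma$ by applying Lemma \ref{seminormal} to one crossing at a time. The only crossings that produce two terms are those of equal letters. Since no unit contains a letter twice, each vertex gives at most one such crossing in $\tau$. The two terms are distinguished by the labels of the two letters concerned, and later crossings do not alter these labels. So at most one sequence of choices leads from $y_\sigma$ to a given basis vector.

Consequently each non-zero entry is, up to sign, a single product. It has one factor $(t_a-t_b)^{-1}$ for each crossing of equal letters, and one factor $P_{i,j}(t_a,t_b)$ for each other crossing. The latter is $\pm1$ unless $i$ and $j$ are neighbors.

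If the two exchanged units are not blocks of the same chain, only boundedly many factors differ from $\pm1$. So suppose that they are both $D$-blocks. By Lemma \ref{blocks}, applied to $\sigma$, the letters from $D^\circ$ in the first block initially share one label $a$, and those in the second block share one label $b\ne a$. Throughout the computation, all these letters keep labels in $\{a,b\}$. Among them there are $|D^\circ|$ crossings of equal letters. For each of the $|D^\circ|-1$ pairs $l,l+1$ in $D^\circ$ there are two crossings of an $l$ with an $l+1$, and exactly one of them has the letter $l$ on the left. In a non-zero term, that crossing contributes $\pm(t_a-t_b)$, and the other contributes $1$. So the crossings within $D^\circ$ contribute $\pm(t_a-t_b)^{-1}$ altogether. Only boundedly many of the remaining factors differ from $\pm1$.

In all cases, an entry is zero or, up to sign, a product of boundedly many factors taken from a finite set.
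\end{proof}

\subsection{Proof of Theorem \ref{good}}
Let $\overline A$ be the image of $A\otimes\Z[t]$ in $\End_{\Z[t]}(Y')$. It is a finitely generated $\Z[t]$-module. By Proposition \ref{finite}, it is a $\Z[t]$-algebra generated by matrices from a finite set depending only on $d$, and $e$ acts as a diagonal matrix with entries $0$ and $1$. Hence the ring
$$
E=e\overline Ae/(t)e\overline Ae
$$
is finitely generated as an abelian group, and it belongs to a finite list of rings that depends only on $d$.

For each ring $E$ in the list, $E\otimes\Q$ has finitely many absolutely simple modules. Choose an $E$-stable lattice in each of them. The image of $E$ has finite index in the endomorphism ring of that lattice. Let $N(d)$ be the largest of these indices, over the whole list. For $p>N(d)$, each of the chosen lattices is simple modulo $p$. The same then holds for any other lattice in the same module.

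Now $eL_\Z$ is a quotient of $eY/(t)eY$, so it is an $E$-module. By Lemma \ref{detect}, it is a lattice in an absolutely simple $E\otimes\Q$-module. Thus, for $p>N(d)$, the space $e(L_\Z/pL_\Z)$ is simple over $eAe$, and hence over $eR_\Z e$. No word of $L_\Z/pL_\Z$ begins or ends with a letter of $\mathcal C$. By Lemma \ref{exist}, $e$ therefore kills no composition factor of this module. It follows that $L_\Z/pL_\Z$ is simple. This completes the proof of MAIN THEOREM.

\subsection{The two consequences}
Let $\k$ be finite. The algebras $R^\La(\beta)$ are split by (K2). So (1) of MAIN THEOREM gives $\dim\End(P)\le B(d)$ for each indecomposable projective module $P$. If there are at most $m$ simple modules, the basic algebra has dimension at most $mB(d)$. There are only finitely many $\k$-algebras of a given dimension. This proves the theorem on Morita classes.

In type $C^{(1)}_\ell$, the algebra $R^\La(\beta)$ is graded cellular over every field, and the graded characters of its cell modules $S^\lambda$ do not depend on the field \cite{EM24}. If $P$ is the projective cover of $L$, then Brauer reciprocity gives
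$$\sum_\lambda[S^\lambda:L]^2=[P:L]\le B(d).$$
The graded decomposition numbers are determined by the graded characters of the cell modules and of the simple modules. So (2) of MAIN THEOREM gives the remaining statement on affine type C.

\end{document}
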